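# Finite-time blow-up arbitrarily close to equilibrium in two-dimensional inertial magnetohydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the unforced two-dimensional MHD equations with electron inertia can become singular in finite time. This happens arbitrarily close to rest: every one-dimensional magnetic equilibrium on the torus, spectrally stable or not, is a $C^\infty$ limit of initial data whose vorticity and current gradient blow up at a single point. The same proof gives blow-up from arbitrarily small smooth perturbations of every nonconstant stratified equilibrium of the periodic inviscid Boussinesq equations.

## 1. Introduction

### 1.1 Results

Let $\mathbb T^2$ be a rectangular torus with arbitrary periods. Write $\xi^\perp=(-\xi_2,\xi_1)$ and $\{f_1,f_2\}=\nabla^\perp f_1\cdot\nabla f_2$. We consider
$$\partial_t\omega+\{\psi,\omega\}=\{F,\Phi\},\qquad \partial_tF+\{\psi,F\}=0,\qquad \Delta\psi=\omega,\tag{1.1}$$
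with velocity $u=\nabla^\perp\psi$ and one of the two closures
$$\text{(M)}\quad(1-\Delta)\Phi=F,\qquad\qquad\text{(B)}\quad\Phi=x_2 .$$
Case (M) is inertial MHD, the model of collisionless reconnection studied by Ottaviani and Porcelli [OP]. The magnetic field is $\nabla^\perp\Phi$ and the current is $J=F-\Phi$. Since the periods are arbitrary, every positive electron skin depth is covered. Case (B) is the inviscid Boussinesq system.

**Theorem 1.** Consider (M). Let $\Phi_*(x_1)$ be any smooth periodic function and let $F_*=\Phi_*-\Phi_*''$. For every $m\in\mathbb N$ and $\varepsilon>0$ there are $T_*<\infty$, $x_*\in\mathbb T^2$ and a solution $(\omega,F)\in C^\infty([0,T_*)\times\mathbb T^2)$ of (1.1) such that:

1. $\|\omega(0)\|_{C^m}+\|F(0)-F_*\|_{C^m}<\varepsilon$.
2. $\|\omega(t)\|_{L^\infty}$ and $\|\nabla F(t)\|_{L^\infty}$ tend to infinity along a sequence of times increasing to $T_*$.
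3. $u$ and $F$ stay bounded in $C^\alpha$ for every $\alpha<1$, and extend smoothly to $([0,T_*]\times\mathbb T^2)\setminus\{(T_*,x_*)\}$.

Since $\nabla\Phi$ stays bounded, $\nabla J$ blows up as well. Smooth solutions are unique, by the usual $L^2$ estimate for $(u,F)$, so $T_*$ is the maximal existence time.

**Theorem 2.** Consider (M) or (B). Let $(0,F_*)$ be a smooth static equilibrium, so that $\{F_*,\Phi_*\}=0$. Suppose that $\nabla F_*\cdot\nabla\Phi_*<0$ at some point $y_0$. Then the conclusions of Theorem 1 hold.

In case (B), every nonconstant periodic stratification $F_*(x_2)$ satisfies the hypothesis.

*Theorem 2 implies Theorem 1.* Take a zero $x^0$ of $\Phi_*'$. After an arbitrarily $C^\infty$-small change of the profile, $\Phi_*'(x^0)=0$ while $\Phi_*''(x^0)$ and $\Phi_*'''(x^0)$ are nonzero. The new profile is still an equilibrium. Now $\Phi_*'$ changes sign at $x^0$ and $F_*'(x^0)=-\Phi_*'''(x^0)\neq0$. Hence $F_*'\Phi_*'<0$ on one side of $x^0$. ∎

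### 1.2 Previous results and what is new

Ottaviani and Porcelli [OP] observed rapidly narrowing current layers in (M). The strongest rigorous instability result we know for (M) is due to Choi [Ch]. For $\Phi_*=\sin kx_1$ with $k\ge2$, he proved that arbitrarily small perturbations reach a fixed small size in $H^{s-1}\times H^s$, for integers $s\ge4$. He showed that $k=1$ has no unstable spectrum, and noted that his theorem does not give current-sheet formation. If the term $\{\Phi,\omega\}$ is added to the $F$ equation, Constantin and Hu [CoH] proved global regularity and constructed reconnecting solutions; see also [BCGH].

For fluid equations, Chen and Hou [CH] proved blow-up for Boussinesq with smooth data and a boundary. Without boundary, the layer cascades of Córdoba and Martínez-Zoroa [CM] led to forced Boussinesq blow-up, first with a force of finite regularity [CLM] and then with a smooth force [AB]. Unforced blow-up from smooth data was proved for 3D Euler in [OA] and for the porous media equation in [Z]. The recent preprint [Ax] concerns axisymmetric Euler and cites a preprint entitled *On finite-time blow-up of the 2D inviscid Boussinesq equations*. We have not been able to consult the latter, so we claim no priority for the bare existence of a Boussinesq singularity.

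To our knowledge, two things are new.

* Global regularity fails for inertial MHD, in contrast with the model of [CoH].
* Blow-up occurs in every $C^\infty$ neighbourhood of a prescribed nonzero steady state. The theorems of [OA, Z] assert the existence of a specially built datum. For the equilibria $\sin kx_1$, Theorem 1 replaces escape to a fixed small size by escape to infinity in finite time, and it includes $k=1$.

The singularity is a collapse of nested current layers, in which $J$ itself stays bounded. It is driven by an interchange (Rayleigh–Taylor) instability, not by the tearing mode. We make no claim about magnetic topology, about generic data, or about the symmetry class used in [Ch].

### 1.3 Method

We add infinitely many localized, rapidly oscillating shear layers around one particle. The amplitude of each layer solves a linear second-order ODE, as in short-wave stability theory [FV, LH].

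The cascade strategy comes from [CM, CLM, AB]. From [OA] (see also [Z]) we take three ideas. Every layer is seeded in the initial data. An asymmetric profile preserves an upper bound on the pressure Hessian. That bound allows the non-oscillating corrections to be found from a boundary value problem in time, by the convexity of the action that goes back to Brenier [Br].

We add three ingredients.

* A quadratic Lagrangian formulation, in which finite-order expansions suffice (§§2–3).
* A self-reproducing mechanism that needs no force (§4). If the amplitude of a layer has an almost stationary inflection point, it amplifies a suitable next layer exponentially and gives it such a point too.
* A three-layer orbit from the equilibrium to the first such inflection point (§5), with a choice of scales that joins it to the cascade (§6).

**Conventions.** Constants $C,c>0$ may depend on $F_*$ and on the torus. In powers such as $P^C$, $L^C$ and $p^C$ the exponent is absolute. A dot denotes $\partial_t$. We write the proof of Theorem 2 for (M). For (B), set $\phi=X_2$ and delete $h,g,\chi_1,\chi_2$, the third and fourth equations, and every term containing $\mathcal A^{-1}$.

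## 2. Lagrangian formulation

A *configuration* on a time interval $I$ is a smooth triple $U=(X,h,g)$ of functions of $(t,y)$. Here $X-y$ is periodic with values in $\mathbb R^2$, and $h,g$ are periodic and complex. Put $Z=X_1+\mathrm iX_2$ and $\phi=\operatorname{Re}h$. The *residual* $E(U)$ has components
$$\begin{aligned}E_1&=\textstyle\sum_l\{\ddot X_l,X_l\}-\{F_*,\phi\},&E_2&=\{X_1,X_2\}-1,\\E_3&=g-\mathrm i\{Z,h\},&E_4&=h+\mathrm i\{\bar Z,g\}-F_*.\end{aligned}\tag{2.1}$$
The equilibrium $U_*=(y,\Phi_*,(\partial_1+\mathrm i\partial_2)\Phi_*)$ has zero residual. Let $M=\nabla X=(\partial_jX_i)$.

**Lemma 2.1.** Suppose $E(U)=0$. Subtract from $X$ the spatial mean of $X-y$. Then $u=\dot X\circ X^{-1}$ and $F=F_*\circ X^{-1}$ solve (1.1), and
$$\omega\circ X=\textstyle\sum_l\{\dot X_l,X_l\},\qquad|\nabla F|\circ X=|M\nabla^\perp F_*|.\tag{2.2}$$

*Proof.* The subtraction does not change $E$. Each $X(t)$ is a degree-one map of the torus with Jacobian one. It is therefore a diffeomorphism and preserves brackets. So $u$ is divergence free with mean zero, $F$ is transported, and (2.2) holds.

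In Eulerian variables $\mathrm i\{Z,\cdot\}=\partial_1+\mathrm i\partial_2$ and $\mathrm i\{\bar Z,\cdot\}=-(\partial_1-\mathrm i\partial_2)$. Thus $\Phi=h\circ X^{-1}$ solves $(1-\Delta)\Phi=F$, and in particular is real. Finally, $E_1=0$ says that $\partial_t(\omega\circ X)=\{F,\Phi\}\circ X$. ∎

The *jet* of $U$ is the $3\times2$ matrix $D=\nabla(X,\phi)$. For any function $f$ we write $[f]=\max_{i\le2}|\partial_t^if|$, pointwise. All our configurations satisfy $|E_2|\le\frac12$, so $|M^{-1}|\le2|M|$.

For a vector $e\ne0$ put
$$v=Me,\qquad\rho=|v|^2,\qquad\kappa=-\partial_eF_*\,\partial_e\phi .$$
The *amplitude equation* in direction $e$ is
$$\partial_t(\rho\dot a)=\kappa a.\tag{2.3}$$
It does not depend on the length of $e$. Define the quadratic form
$$\mathcal H(\xi)=(\xi\cdot\nabla\phi)(\xi\cdot\nabla F_*)-\ddot M\xi\cdot M\xi,$$
which plays the role of the pressure Hessian. We call $U$ *$K$-convex* on a time interval if $\mathcal H(\xi)\le K|M\xi|^2$ there, for all $y$ and $\xi$. For $w=|v|a$, equation (2.3) becomes
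$$\ddot w=\Omega_ew,\qquad\Omega_e=\frac{\partial_t^2|v|}{|v|}+\frac\kappa\rho\ \ge\ -\frac{\mathcal H(e)}\rho .\tag{2.4}$$

Put $\mathbf g=M^{-T}\nabla\phi$ and
$$\Theta(a)=\frac{\det M}\rho\;v^\perp\cdot\big(a\,\partial_eF_*\,\mathbf g+2\dot a\,\dot v\big).\tag{2.5}$$
This too is independent of the length of $e$. For a unit vector $e$ we always write $n=e^\perp$. Expanding $\partial_n\phi=\mathbf g\cdot Mn$ in the basis $v,v^\perp$ gives
$$\frac{\det M}\rho\,v^\perp\cdot\mathbf g=\partial_n\phi-\frac{v\cdot Mn}\rho\,\partial_e\phi.\tag{2.6}$$

**Lemma 2.2.** Fix a label $y$, a unit vector $e$ and a solution $a$ of (2.3). Let $S=\mathrm{Id}+a\,e\otimes n$, so that $S\xi=\xi+a(n\cdot\xi)e$. The form $\mathcal H'$ of the jet $DS$ satisfies
$$\mathcal H'(\xi)=\mathcal H(S\xi)-(n\cdot\xi)^2\,\Theta(a).$$

*Proof.* Expansion gives $\mathcal H'(\xi)=\mathcal H(S\xi)-(n\cdot\xi)\,\mathbf b\cdot MS\xi$, where $\mathbf b=a\,\partial_eF_*\,\mathbf g+2\dot a\dot v+\ddot av$. Equation (2.3) says that $\mathbf b\cdot v=0$. Moreover $v^\perp\cdot MS\xi=(n\cdot\xi)\det M$. ∎

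## 3. Adding one layer

Write $\|\cdot\|_k$ for the norm of $C^k(I\times\mathbb T^2)$, where $I$ is compact and $|I|\ge1$. Seeley extension [Se], followed by convolution with a kernel whose higher moments vanish, gives smoothing operators $S_\Xi$ for $\Xi\ge1$ with
$$\|S_\Xi f\|_k\le c_k\Xi^k\|f\|_0,\qquad\|f-S_\Xi f\|_k\le C_{k,l}\,\Xi^{k-l}\|f\|_l\quad(k\le l).$$
The constants do not depend on $I$. Fix these $c_k$. We say that $U$ has *size $P$* if $\|U-U_*\|_k\le c_kP^{k+1}$ for all $k\ge0$.

Let $\mathbb P$ be the orthogonal projection onto the space $L^2_\sigma$ of divergence-free fields. Let $\mathcal A=1-\sum_l\{X_l,\{X_l,\cdot\}\}$. This is the self-adjoint operator with quadratic form $\|f\|_{L^2}^2+\|M\nabla^\perp f\|_{L^2}^2$, so $0\le\mathcal A^{-1}\le1$. Define the *Jacobi operator* $\mathcal J:H^2(I;L^2_\sigma)\to L^2(I;L^2_\sigma)$ by
$$\mathcal J\eta=\mathbb P\Big(M^T\partial_t^2(M\eta)-\ddot M^TM\eta+\big(\eta\cdot\nabla\phi-\mathcal A^{-1}(\eta\cdot\nabla F_*)\big)\nabla F_*\Big).$$
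With $d(t)=\sup_y[D]$ and $\mathcal M=\mathbb PM^TM$, it has the form
$$\mathcal J=\mathcal M\partial_t^2+\mathcal B_1\partial_t+\mathcal B_0,\qquad\|\mathcal M^{-1}\|+\|\mathcal B_1\|+\|\mathcal B_0\|\le Cd(t)^2\ \text{ on }L^2_\sigma.\tag{3.1}$$
We call $U$ *$P$-solvable* if every $f\in L^2(I;L^2_\sigma)$ equals $\mathcal J\eta$ for some $\eta$ with $\|\eta\|_{H^2L^2}\le P\|f\|_{L^2L^2}$. No initial condition is imposed.

**Proposition 3.1.** There are absolute constants $Q_*,C_1\ge1$ such that for all integers $Q\ge Q_*$ and $N\ge1$ there is $P_*(Q,N)$ with the following property. Let $P\ge P_*(Q,N)$, $\lambda=P^Q$ and $1\le|I|\le P$. Assume:

* **(a)** $U$ has size $P$, is $P$-solvable, and $\|E(U)\|_0\le\lambda^{-2}$.
* **(b)** $e$ is a unit vector, $a$ solves (2.3) at $y_0$, and $w=|v||a|$ satisfies $0<w\le P$, $|\dot w|\le Pw$, and $w(t')\le Pw(t)$ for $t'\le t$.

Then there are a configuration $U'$ of size $\lambda^2$ with $\|E(U')\|_0\le\lambda^{-N}$, and a function $r(y)$ supported in $|y-y_0|\le P^{-10}$ with $-1/P\le r\le1$ and $r(y_0)=1$, such that
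$$\big[D'-D(\mathrm{Id}+r\,a\,e\otimes n)\big]\le1/P\tag{3.2}$$
and, for $i+|\gamma|\le N$,
$$|\partial_t^i\partial_y^\gamma(U'-U)|\le\lambda^{-1}P^{C_1(1+i+|\gamma|)}\big(1+\lambda^{|\gamma|}\,w(t)\,\mathbf 1_{|y-y_0|\le1/P}\big).\tag{3.3}$$

*Proof.* Put $\ell=P^{-C'}$ and $L=P^{C''}$. We choose $C'\ge10$, then $C''\ge C'$, then $Q_*$, each a sufficiently large absolute constant. Below, the constants $C_k$ may depend on $k$, $N$ and $U_*$, but not on $P,\lambda,U,e,a$.

Let $s\in\mathbb R/2\pi\mathbb Z$ be an extra variable. For $W(t,y,s)$, let $\langle W\rangle$ be the $s$-average and let $\tilde W=W-\langle W\rangle$. Write $W\in\mathcal S(B)$ if $\tilde W=0$ for $|y-y_0|\ge\ell$ and every derivative $\partial^k$ of order $k\ge0$ in $(t,y,s)$ satisfies
$$|\partial^k\langle W\rangle|\le C_kBL^k,\qquad|\partial^k\tilde W|\le C_kBL^k\,w(t)/P.$$
Since $w\le P$, we have $\mathcal S(B)\,\mathcal S(B')\subset\mathcal S(BB')$. Each derivative costs a factor $L$. All coefficients built from $U$ below, including $M^{-1}$ and $1/\rho$, lie in $\mathcal S(L^C)$. The inequality $\|E\|_k\le C_k\|E\|_0^{1/2}\|E\|_{2k}^{1/2}$ gives
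$$E(U)\in\mathcal S(\lambda^{-1}L).\tag{3.4}$$

We will eventually set $s=\lambda n\cdot(y-y_0)$. Accordingly, let $E^\lambda$ be (2.1) with every bracket replaced by
$$\{f_1,f_2\}+\lambda(\partial_ef_1\,\partial_sf_2-\partial_sf_1\,\partial_ef_2).$$
Since (2.1) is quadratic,
$$E^\lambda(U+V)=E(U)+dE(U)V+\lambda\mathcal L^{\rm f}V+B_0(V,V)+\lambda B_1(V,\partial_sV).\tag{3.5}$$
Here $dE(U)$ is the ordinary linearization, $\mathcal L^{\rm f}$ is linear, and $B_0,B_1$ are real-bilinear differential expressions with constant coefficients. As $M$ is invertible, every variation can be written uniquely as
$$V=\eta\cdot\nabla U+(0,\chi_1,\chi_2),$$
with $\eta$ a real vector field and $\chi_1,\chi_2$ complex.

**Step 1: the slow linear problem.** Let $V$ be independent of $s$. Define
$$\begin{aligned}\mathcal L^{\rm s}_1V&=\operatorname{curl}\big(M^T\partial_t^2(M\eta)-\ddot M^TM\eta+(\eta\cdot\nabla\phi+\operatorname{Re}\chi_1)\nabla F_*\big),\\\mathcal L^{\rm s}_2V&=\operatorname{div}\eta,\\\mathcal L^{\rm s}_3V&=\chi_2-\mathrm i\{Z,\chi_1\}-g\operatorname{div}\eta,\\\mathcal L^{\rm s}_4V&=\chi_1+\mathrm i\{\bar Z,\chi_2\}+\mathrm i\{E_2,\chi_1\}+\operatorname{div}(F_*\eta)-h\operatorname{div}\eta .\end{aligned}$$
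We use the identities $\{f_1,f_2\}=\operatorname{curl}(f_1\nabla f_2)$ and $\{\eta\cdot\nabla f_1,f_2\}+\{f_1,\eta\cdot\nabla f_2\}=\operatorname{div}(\{f_1,f_2\}\eta)$. They give
$$(dE(U)-\mathcal L^{\rm s})V=\big(0,\ \operatorname{div}(E_2\eta),\ \operatorname{div}(E_3\eta),\ \operatorname{div}(E_4\eta)-\mathrm i\{E_2,\chi_1\}\big).\tag{3.6}$$

*Claim.* If $f\in\mathcal S(B)$ is independent of $s$ and $\int f_1\,dy=\int f_2\,dy=0$, then $\mathcal L^{\rm s}V=f$ has an $s$-independent solution in $\mathcal S(BL^C)$.

Set $\eta=\nabla\Delta^{-1}f_2+\eta_0$ with $\operatorname{div}\eta_0=0$, and eliminate $\chi_2$ by the third equation. The Jacobi identity gives
$$\chi_1-\{\bar Z,\{Z,\chi_1\}\}+\mathrm i\{E_2,\chi_1\}=\mathcal A\chi_1 .$$
So the fourth equation reads $\mathcal A\chi_1=-\eta_0\cdot\nabla F_*+(\text{known terms})$. The first equation then follows from $\mathcal J\eta_0=\nabla^\perp\Delta^{-1}f_1+\mathbb P(\text{known terms})$.

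To estimate the solution, call an operator *tame* if its conjugate by a translation in $y$ depends smoothly on the translation, with $k$-th derivatives of norm at most $C_kP^{C(k+1)}$. These derivatives are the $k$-fold commutators with $\partial_y$. By the Leibniz rule, products and adjoints of tame operators are tame. So is the inverse of a tame operator, if that inverse has norm at most $P^C$.

The map $\mathcal A:H^1\to H^{-1}$ is tame and has an inverse of norm at most $P^C$. Hence $\mathcal A^{-1}$ and $\mathcal J$ are tame. Solvability gives $\mathcal J\mathcal J^*\ge P^{-2}$, where $\mathcal J^*$ is the Hilbert space adjoint. Therefore $\mathcal J^*(\mathcal J\mathcal J^*)^{-1}$ is a tame right inverse. It bounds all $y$-derivatives of $\eta_0$ in $H^2L^2$, at a cost $L$ per derivative and an overall loss $L^C$.

At each fixed time, $\mathcal A^{-1},\mathcal M^{-1},\mathcal B_0,\mathcal B_1$ are tame. Their $i$-th time derivatives obey the same bounds with an extra factor $C_iP^{Ci}$. Solving (3.1) for $\ddot\eta_0$ and differentiating therefore bounds the higher time derivatives inductively, again at a cost $L$ each. Sobolev embedding proves the claim.

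**Step 2: the fast linear problem.** Write $\eta=\alpha e+\eta_nn$. Direct computation gives
$$\begin{aligned}\mathcal L^{\rm f}_1V&=\partial_s\big(\ddot v\cdot M\eta-v\cdot\partial_t^2(M\eta)-\partial_eF_*\,(\eta\cdot\nabla\phi+\operatorname{Re}\chi_1)\big),\\\mathcal L^{\rm f}_2V&=\partial_s(\eta_n\det M),\\\mathcal L^{\rm f}_3V&=-\mathrm i\,\partial_s\big(\chi_1\,\partial_eZ+\eta_n\{Z,h\}\big),\\\mathcal L^{\rm f}_4V&=\mathrm i\,\partial_s\big(\chi_2\,\partial_e\bar Z+\eta_n\{\bar Z,g\}\big).\end{aligned}$$
The unknown $\alpha$ enters only the first line, as $-\partial_s(\partial_t(\rho\dot\alpha)-\kappa\alpha)$.

*Claim.* If $f\in\mathcal S(B)$ and $\langle f\rangle=0$, then $\mathcal L^{\rm f}V=f$ has a solution in $\mathcal S(BL^C)$ with $\langle V\rangle=0$.

Take the mean-zero primitive in $s$. Since $|\partial_eZ|^2=\rho$, the last three equations determine $\eta_n,\chi_1,\chi_2$. What remains is the inhomogeneous form of (2.3) for $\alpha$. We solve it with zero data at the left endpoint of $I$.

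At $y_0$, a fundamental system for (2.4) based at time $t'$ is
$$\frac{w(t)}{w(t')},\qquad w(t)\,w(t')\int_{t'}^tw^{-2}.$$
By (b), the propagator of (2.3) from $t'$ to $t\ge t'$ therefore has norm at most $P^Cw(t)/w(t')$. For $|y-y_0|\le\ell$ the coefficients differ from those at $y_0$ by at most $P^C\ell$. If $C'$ is large, Gronwall's inequality with weight $w$ gives the same propagator bound at $y$, up to a factor 2. So Duhamel's formula preserves the weight $w$ with a loss $P^C$. Differentiating the ODE in $(y,s)$, and using the ODE itself for time derivatives, proves the claim.

Let $\mathsf a(t,y)$ solve (2.3) at $y$, with the same Cauchy data as $a$ at the left endpoint. The same argument gives $|\partial^k\mathsf a|\le C_kP^{C(k+1)}w$ for $|y-y_0|\le\ell$, with $C$ independent of $C'$. For large $C'$ we thus have $[(\mathsf a-a)D]\le P^{-2}$ on this ball.

**Step 3: iteration.** Let $0\le\zeta\le1$ be a standard cutoff to that ball, with $\zeta(y_0)=1$. Choose a periodic mean-zero function $\mathsf f(s)$ with
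$$\mathsf f'(0)=1,\qquad-1/P\le\mathsf f'\le1,\qquad|\mathsf f^{(k)}|\le C_kP^k.$$
To obtain $\mathsf f'$, take a bump with maximum 1 at $0$ and support in $|s|\le1/P$, subtract its mean, and normalize. Set
$$W_0=\zeta\,\mathsf a\,\mathsf f(s)\,\partial_eU .$$
Then $W_0\in\mathcal S(L)$, $\langle W_0\rangle=0$ and $\mathcal L^{\rm f}W_0=0$.

Put $\nu=\lambda^{-1/2}$ and $U_W=U+\nu\langle W\rangle+\nu^2\tilde W$. Define
$$\mathcal E(W)=\nu^{-1}\langle E^\lambda(U_W)\rangle+\widetilde{E^\lambda(U_W)},\qquad\mathcal LW=\mathcal L^{\rm s}\langle W\rangle+\mathcal L^{\rm f}\tilde W .$$
In (3.5) every quadratic term carries a factor $\nu^2$, except $\nu B_1(\langle W\rangle,\partial_s\tilde W)$, which has zero $s$-average. Together with (3.4) and (3.6), this shows that
$$\mathcal E(W)=\mathcal LW+\nu\mathcal N(W).$$
Here $\mathcal N$ is a polynomial of degree two, formed from derivatives, products and $s$-averages, with coefficients in $\mathcal S(L^C)$.

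The first two components of $\langle\mathcal E(W)\rangle$ have zero spatial integral, because $E_1^\lambda$ and $E_2^\lambda$ are divergences of periodic fields in $(y,s)$. So Steps 1 and 2 let us define $W_{i+1}$ by
$$\mathcal L(W_{i+1}-W_i)=-\mathcal E(W_i).$$
Then $\mathcal E(W_0)=\nu\mathcal N(W_0)$ and $\mathcal E(W_{i+1})=\nu(\mathcal N(W_{i+1})-\mathcal N(W_i))$. By induction,
$$W_i\in\mathcal S(L),\qquad\mathcal E(W_i),\ W_{i+1}-W_i\in\mathcal S\big((\nu L^C)^{i+1}\big),$$
with one exponent $C$ for all $i$. Here we have chosen $Q_*$ so that $\nu L^C\le\lambda^{-1/4}$.

**Step 4: evaluation and smoothing.** Take $W=W_{4N+8}$ and let $U''$ be $U_W$ evaluated at $s=\lambda n\cdot(y-y_0)$. This is well defined on the torus because $\tilde W$ is supported in a small ball. By the chain rule $E(U'')$ is the evaluation of $E^\lambda(U_W)$, so $\|E(U'')\|_0\le C_0\lambda^{-N-2}$.

We have $\nu\langle W\rangle\in\mathcal S(\lambda^{-1}L^C)$ and $\tilde W-W_0\in\mathcal S(\nu L^C)$. This gives (3.3) for $U''$, with room to spare. It also gives
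$$[\nabla U''-\nabla U-\partial_sW_0\otimes n]\le C_3\nu L^C .$$
So, for large $Q_*$, (3.2) holds for $U''$ with bound $1/(2P)$ and $r=\zeta\,\mathsf f'(\lambda n\cdot(y-y_0))$.

Finally put $U'=U_*+S_{\lambda^2}(U''-U_*)$. Since $\|U''-U_*\|_0\le\lambda$, the configuration $U'$ has size $\lambda^2$. Since $\|U''-U_*\|_l\le C_l\lambda^{l+1}$, we have $\|U'-U''\|_k\le C_{k,l}\lambda^{2k+1-l}$ for every $l\ge k$. Take $l$ large in terms of $N$, and then $P_*$ large. All the conclusions pass from $U''$ to $U'$. ∎

## 4. One layer amplifies the next

### 4.1 A Riccati equation

**Lemma 4.1.** There is $\mathsf k\in[1,6]$ such that, with $b(z)=\mathsf k(z^2-z^3/3)$, the equation
$$b\,\mathsf m'=1+b'\mathsf m-\mathsf m^2\tag{4.1}$$
has a bounded solution $\mathsf m\ge1$ on $(0,1]$ with the following properties. First, $\mathsf m'>0$ on $(0,1)$. Second, at some $z_*\in(0,1)$ the function $\mu=\mathsf m-b'$ satisfies
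$$\mu=\mu'=0,\qquad\text{and moreover}\qquad bb''=1,\quad(bb'')'<0 .$$

*Proof.* Let $\mathsf k>0$ be arbitrary for now. The constant 1 is a subsolution of (4.1). The function $\mathsf m_+=\frac12(b'+\sqrt{b'^2+4})$ annihilates the right side and has positive derivative on $(0,1)$, so it is a supersolution. Hence the solution with value 1 at $z_0>0$ stays in $[1,\mathsf m_+]$ on $[z_0,1]$.

Two such solutions satisfy
$$b(\mathsf m_1-\mathsf m_2)'=-(\mathsf m_1+\mathsf m_2-b')(\mathsf m_1-\mathsf m_2).$$
Near $0$ we have $\mathsf m_1+\mathsf m_2-b'\ge1$, and $1/b$ is not integrable. So these solutions converge as $z_0\to0$, locally uniformly in $(z,\mathsf k)$. The limit $\mathsf m$ lies in $[1,\mathsf m_+]$, and so is jointly continuous up to $z=0$, where it equals 1. If $\mathsf m=\mathsf m_+$ at a point of $(0,1)$, then $\mathsf m'=0<\mathsf m_+'$ there, which forces $\mathsf m>\mathsf m_+$ just to the left. Hence $\mathsf m<\mathsf m_+$ and $\mathsf m'>0$ on $(0,1)$.

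For $\mathsf k<1$ we have $\mu\ge1-\mathsf k>0$. On $(0,\frac12]$,
$$4bb''-b'^2=\mathsf k^2z^2\big(4-\tfrac{20}3z+\tfrac53z^2\big)>0,$$
which makes $1+\frac34b'$ a supersolution there. Thus $\mu(\frac12)\le1-3\mathsf k/16$, which is negative for $\mathsf k=6$. Choose $\mathsf k\in[1,6]$ with $\min_{[0,1]}\mu=0$, and let $z_*$ be a zero of $\mu$.

Equation (4.1) reads
$$b\mu'+\mathsf m\mu=1-bb''.$$
Since $\mu(0)=1$, we have $z_*\ne0$. If $z_*=1$, then $\mu'(1)>0$, contradicting $\mu\ge0$. So $z_*$ is interior, and there $\mu'=0$, $bb''=1$ and $(bb'')'=-b\mu''\le0$.

The function $bb''=2\mathsf k^2z^2(1-z/3)(1-z)$ is strictly log-concave on $(0,1)$. If $(bb'')'(z_*)=0$, then $b\mu'+\mathsf m\mu>0$ on $(0,z_*)$. An integrating factor would then give $\mu(z_*)>0$, a contradiction. ∎

We fix $\mathsf k,b,\mathsf m,\mu,z_*$ from now on.

### 4.2 The inductive step

Fix constants $K,C_*\ge1$ and times $T_-<t_0<T-\tau$, where $\tau>0$ is small. Put $p=\tau^{-\theta}$, where $\theta>0$ is a small absolute constant. We write $O^*(B)$ for a quantity bounded by $p^CB$, with $C$ independent of $\theta$. We choose $\theta$ so that $p^C\le\tau^{-1/10}$ for the finitely many such exponents that occur. Quantities are evaluated at $y_0$ unless stated otherwise.

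Call a positive solution $w$ of (2.4) on $[T_-,T]$ *growing* if
$$|\dot w(T_-)|\le C_*w(T_-),\qquad\dot w\ge-C_*w,\qquad w(t')\le C_*\mathrm e^{-(t-t')/2}w(t)\quad(t'\le t).$$
We have $\Omega_e\le C\sup[D]^4$. The Riccati equation for $\dot w/w$ then shows that a growing solution satisfies
$$|\dot w|\le C\,(\sup[D])^2\,w.\tag{4.2}$$

Let $e$ be a unit vector and let $a$ solve (2.3) on $[T_-,T]$ with $a(T)=1$. Put
$$\Gamma=\frac{\dot\kappa(T)}{2\rho(T)},\qquad G=\partial_eF_*\,\partial_n\phi(T).$$
We call $(U,e,a)$ *primed at scale $\tau$* if:

* **(W1)** $[D]\le p$ for all $(t,y)$, $|a|+|\dot a|\le p$, $\Gamma\ge1/p$, and $|G|\ge1/p$.
* **(W2)** $|\kappa(T)|\le\tau^2$ and $|\dot a(T)+\Gamma\tau^2|\le\tau^3$.
* **(W3)** $G\,\Theta(a)\ge-\tau^5$ on $[t_0,T]$.

For a primed triple and $|q|\le\tau^{1/2}$ define
$$A=\frac{\mathsf k^2G}{\Gamma^2\rho(T)\,\tau^4},\qquad\sigma=\frac{\mathsf k}{A\Gamma\tau^3},\qquad e_q=\big(\sigma A+\tfrac23\mathsf k+q\big)e-\sigma n,\qquad\hat t=T-\tau+\frac{2\tau}p .$$

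**Proposition 4.2.** Let $\tau$ be small in terms of $K,C_*,F_*$. Let $(U,e,a)$ be primed at scale $\tau$. Suppose $U'$ is obtained from Proposition 3.1 with amplitude $Aa$ and with $P\ge\tau^{-200}$. Then:

1. $[D']\le\tau^{-5}$ everywhere, and $\big|e_q/|e_q|-e\big|\le\tau^3$. If $U$ is $K'$-convex on $[t_0,T]$ with $0\le K'\le K$, then $U'$ is $(K'+\tau^{1/2})$-convex there.
2. At $(\hat t,y_0)$, both $|M'\nabla^\perp F_*|$ and $|\sum_l\{\dot X_l',X_l'\}|$ are at least $\tau^{-1}$.
3. Suppose that for every $|q|\le\tau^{1/2}$, equation (2.4) for $U'$ and $e_q$ has a growing solution $w_q$, with Cauchy data at $T_-$ independent of $q$. Then there are $q$ and $T'\in(\hat t+c\tau,T)$ with the following property. Let $e'=e_q/|e_q|$, and let $a'$ be the multiple of $w_q/|M'e'|$ with $a'(T')=1$. Then $(U',e',a')$ is primed on $[T_-,T']$ at scale $\tau'=\tau^{50/\theta}$, and
$$[a']\le\mathrm e^{-cp}\qquad\text{for }t\le\hat t.\tag{4.3}$$

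*Proof.* By (W1), the quantities $\rho$, $\Gamma$, $|G|$, $|\partial_eF_*|$, $\tau^4|A|$ and $|\sigma|/\tau$ all lie between $p^{-C}$ and $p^C$.

**Part 1.** The first two bounds follow from these estimates and (3.2). For convexity, note that $[D'-D]\le1/P$ off the support of $r$. On the support, $D$ and $\nabla F_*$ differ from their values at $y_0$ by at most $1/P$ in $C_t^2$, because $U$ has size $P$. So we may apply Lemma 2.2 at $y_0$ with amplitude $r(y)Aa$, up to an error $C\tau^{-20}P^{-1}|M'\xi|^2$.

The constant $A$ has the sign of $G$. Using (W3) where $r\ge0$, and $r\ge-1/P$ where $r<0$, we get $-rA\Theta(a)\le p^C\tau$. Also $|n\cdot\xi|=|n\cdot S\xi|\le2p\,|MS\xi|$. This proves part 1.

**The window.** Put $t=T+\tau(z-1)$ with $z\in[0,1]$. By (W2),
$$\kappa=2\rho(T)\Gamma\tau(z-1)+O^*(\tau^2)\quad\text{in }C^1_z .$$
Integrating (2.3) back from $T$ gives $\dot a=O^*(\tau^2)$ and $a=1+O^*(\tau^3)$. Hence $\ddot a=2\Gamma\tau(z-1)+O^*(\tau^2)$. Now $b(1)=\frac23\mathsf k$, $b'(1)=\mathsf k$ and $b''=2\mathsf k(1-z)$. Therefore
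$$\hat b:=\tfrac23\mathsf k+\sigma A(1-a)=b+O^*(\tau)\quad\text{in }C^2_z.\tag{4.4}$$

**Part 2.** Multiplying the jet by $\mathrm{Id}+Aa\,e\otimes n$ adds $Aa\,\partial_eF_*\,v$ to $M\nabla^\perp F_*$. It adds $-A\rho\dot a$ to $\sum_l\{\dot X_l,X_l\}=\dot Me\cdot Mn-\dot Mn\cdot Me$. By (4.4), at $z=2/p$ these terms have size at least $p^{-C}\tau^{-4}$ and $p^{-C}\tau^{-2}$. The remaining terms are $O^*(1)$.

**Part 3: the new amplitude equation.** A subscript $q$ refers to $U'$ and the direction $e_q$. The definitions give
$$(\mathrm{Id}+Aa\,e\otimes n)e_q=(\hat b+q)e-\sigma n,\qquad\partial_{e_q}F_*=\frac{\mathsf k}{\Gamma\tau^3}\,\partial_eF_*\,\big(1+O^*(\tau^3)\big).\tag{4.5}$$
So, up to the negligible error from (3.2),
$$\tau^2\kappa_q=\frac{\mathsf k}{\Gamma\tau}\Big((\hat b+q)\kappa+\sigma\,\partial_eF_*\,\partial_n\phi\Big)\big(1+O^*(\tau^3)\big).$$
Since $\mathsf k\sigma G/(\Gamma\tau)=\rho(T)$, we obtain
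$$\begin{aligned}v_q&=(b+q)\,v(T)+O^*(\tau)&&\text{in }C_z^2,\\\tau^2\kappa_q&=\rho(T)\big(1-(b+q)b''\big)+O^*(\tau)&&\text{in }C^1_z.\end{aligned}\tag{4.6}$$
On $[1/p,1]$ we have $b+q\asymp z^2$. The terms containing $b''$ cancel in (2.4), leaving
$$\tau^2\Omega_q=(b+q)^{-2}+O^*(\tau).$$

Put $Y=\partial_zw_q/w_q$ and $\tilde Y=\mathsf m/(b+q)$. By (4.1), $\partial_z\tilde Y+\tilde Y^2=(1+q\mathsf m')/(b+q)^2$. Hence
$$\partial_z(Y-\tilde Y)+(Y+\tilde Y)(Y-\tilde Y)=-\frac{q\,\mathsf m'}{(b+q)^2}+O^*(\tau).$$
Because $w_q$ is growing, $-C_*\tau\le Y\le C\tau^{-9}$. In particular $Y+\tilde Y\ge c/z^2$. The value of $Y-\tilde Y$ at $z=1/p$ is therefore damped by a factor $\mathrm e^{-cp}$ before $z=2/p$. For $z\in[2/p,1]$ we get
$$Y-\tilde Y=-qI_q(z)+O^*(\tau),\qquad I_q(z)=\int_{1/p}^z\frac{\mathsf m'(z')}{(b(z')+q)^2}\exp\Big(-\int_{z'}^z(Y+\tilde Y)\Big)dz'.\tag{4.7}$$
Thus $|Y-\tilde Y|\le1$ on $[2/p,1]$, and so $Y+\tilde Y\le C$ on $[z_*/2,1]$. Since $\mathsf m'>0$, it follows that $I_q\ge c>0$ near $z_*$.

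Also $Y\ge cp^2$ on $[2/p,3/p]$, so $w_q$ increases by a factor $\mathrm e^{cp}$ there. As $w_q$ is growing,
$$w_q(t)\le C\mathrm e^{-cp}\,w_q(t')\qquad\text{for }t\le\hat t,\quad t'\ge\hat t+\tau/p.\tag{4.8}$$

**Part 3: the choice of $q$.** By (4.6) and Lemma 4.1, $\kappa_q$ has a unique zero $z_q$ near $z_*$. This zero is simple and continuous in $q$, and $z_q=z_*+O(\tau^{1/2})$. At $z_q$, the number $\Gamma_q=\dot\kappa_q/(2\rho_q)$ is positive and comparable to $\tau^{-3}$.

Let $a_q=w_q/|v_q|$. By (4.6) and (4.7),
$$\tau\,\frac{\dot a_q}{a_q}=\frac\mu{b+q}-qI_q+O^*(\tau)\qquad\text{on }[2/p,1].\tag{4.9}$$
Since $\mu$ has a double zero at $z_*$, we have $\mu(z_q)=O(\tau)$. So at $z_q$ the quantity (4.9) is at most $-c\tau^{1/2}$ when $q=\tau^{1/2}$, and at least $c\tau^{1/2}$ when $q=-\tau^{1/2}$. By the intermediate value theorem, there is $q$ for which
$$\dot a_q/a_q+\Gamma_q\tau'^2=0\qquad\text{at }z_q .$$
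Let $T'=T+\tau(z_q-1)$. Then (W2) holds at scale $\tau'$, with both left sides equal to zero.

**Part 3: the remaining conditions.** The new value of $p$ is $\tau^{-50}$. Since $w_q$ is growing and $[D']\le\tau^{-5}$, we have $|a'|\le C\tau^{-10}$ and $|\dot a'|\le C\tau^{-10}|a'|$. Estimate (4.3) follows in the same way from (4.8), using (2.3) for $\ddot a'$.

Multiplying the jet by a shear leaves $\mathbf g$ unchanged, so $\mathbf g'=\mathbf g(T)+O^*(\tau)$ on the window. By (2.6), (W1) and (W2),
$$|v(T)^\perp\cdot\mathbf g(T)|\ge p^{-C}.\tag{4.10}$$
At $T'$ we have $\partial_{e'}\phi'=0$. Hence $|G'|=|\partial_{e'}F_*|\,|M'^T\mathbf g'|\ge p^{-C}\tau^5$. This completes (W1).

For $t\le\hat t$, condition (W3) follows from (4.3). On $[\hat t,T']$, formulas (4.5), (4.6), (4.9) and (4.10) give
$$|\partial_{e_q}F_*\;v_q^\perp\cdot\mathbf g'|\ge p^{-C}\tau^{-3},\qquad\Big|\frac{\dot a_q}{a_q}\,v_q^\perp\cdot\dot v_q\Big|\le p^C\tau^{-2}.$$
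So the first term in (2.5) dominates the second and never vanishes. By (2.6) it equals $G'$ at $T'$. Thus $G'\Theta(a')>0$ on $[\hat t,T']$. ∎

## 5. Leaving the equilibrium

The equations are invariant under $(\omega,F)\mapsto(c\omega,cF)(ct)$ in case (M), and under $(\omega,F)\mapsto(c\omega,c^2F)(ct)$ in case (B). So we may assume that $\nabla F_*\cdot\nabla\Phi_*=-1$ at $y_0$. The two gradients are parallel. In this section, vectors are written in a positively oriented orthonormal basis whose first vector is parallel to them.

Let $D_*$ be the jet of $U_*$. For a jet of the form $D_*(y_0)M(t)$ and a direction $\xi$, the coefficients of (2.3) are $\rho=|M\xi|^2$ and $\kappa=\xi_1(M\xi)_1$. We define three *model layers* for $t\le0$, starting from $M=\mathrm{Id}$. Each layer multiplies $M$ on the right by $\mathrm{Id}+a\,e\otimes n$.

* The first has direction $(1,0)$ and amplitude $-\mathrm e^t$.
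* The second has direction $(1,1)/\sqrt2$ and amplitude $2\Lambda\mathsf c(t)$, where $\Lambda>0$ is a parameter. With $\beta=1-\mathrm e^t$, we now have $M(1,1)=(\beta,1)$. So we take
$$\partial_t\big((1+\beta^2)\dot{\mathsf c}\big)=\beta\,\mathsf c,\qquad\mathsf c\sim\mathrm e^{t/\sqrt2}\quad(t\to-\infty).$$
* The third has direction $(1,0)$. Now $M(1,0)=(1-\Lambda\beta\mathsf c,\,-\Lambda\mathsf c)$, so
$$\kappa_\Lambda=1-\Lambda\beta\mathsf c,\qquad\rho_\Lambda=\kappa_\Lambda^2+\Lambda^2\mathsf c^2 .$$
Let $a_\Lambda$ be the solution of (2.3) with $a_\Lambda\sim\mathrm e^t$ as $t\to-\infty$.

The coefficients converge exponentially as $t\to-\infty$. By standard asymptotic integration, these solutions exist, are unique, and depend continuously on $\Lambda$. Their asymptotics may be differentiated and are locally uniform in $\Lambda$.

**Lemma 5.1.** There is a compact interval of parameters $\Lambda$, and a continuous function $T(\Lambda)<0$ on it, such that:

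* $\kappa_\Lambda=0<\dot\kappa_\Lambda$ at $T(\Lambda)$, and $\kappa_\Lambda$ has exactly one earlier zero;
* $a_\Lambda>0$ on $(-\infty,T(\Lambda)]$;
* $\dot a_\Lambda(T(\Lambda))$ takes both signs.

*Proof.* Since $\beta\ge0$, both $\mathsf c$ and $\dot{\mathsf c}$ are positive. We first show that $\beta\mathsf c$ has exactly one critical point in $(-\infty,0)$. The function $Y=\dot{\mathsf c}/\mathsf c$ satisfies
$$\dot Y=\frac{\beta+2\beta(1-\beta)Y}{1+\beta^2}-Y^2,\qquad\partial_t\log(\beta\mathsf c)=Y-\frac{1-\beta}\beta .$$
While $\beta\ge\frac23$ we have $\dot Y\ge\frac6{13}-Y^2$. So $Y>\frac12$ in that range, and it contains no critical point. At a critical point with $\beta<\frac23$,
$$\partial_t^2\log(\beta\mathsf c)=\frac{\beta+2(1-\beta)^2}{1+\beta^2}-\frac{(1-\beta)(2-\beta)}{\beta^2}\le(2-\beta)\Big(\frac1{1+\beta^2}-\frac{1-\beta}{\beta^2}\Big)<0 .$$
Thus every critical point is a strict maximum. Since $\beta\mathsf c$ vanishes at both ends, there is exactly one.

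Let $\Lambda_0=1/\max(\beta\mathsf c)$. For $\Lambda>\Lambda_0$, the function $\kappa_\Lambda$ has exactly two zeros $T^-(\Lambda)<T(\Lambda)<0$. Both are simple, and $\kappa_\Lambda<0$ between them. At $\Lambda=\Lambda_0$ we have $\kappa\ge0$, so $a$ and $\dot a$ are positive.

Let $(\Lambda_0,\Lambda_1)$ be the maximal interval on which $a_\Lambda>0$ on $(-\infty,T(\Lambda)]$. Near $\Lambda_0$ we have $\dot a_\Lambda(T(\Lambda))>0$. Suppose, for a contradiction, that $\dot a_\Lambda(T(\Lambda))\ge0$ on the whole interval.

The function $\rho_\Lambda\dot a_\Lambda$ starts from $0$, increases until $T^-$, and then decreases until $T$. So $a_\Lambda$ is nondecreasing on $(-\infty,T]$. This property would pass to a finite endpoint $\Lambda_1$ and keep $a_{\Lambda_1}$ positive, contradicting maximality. Hence $\Lambda_1=\infty$.

Now $\Upsilon=\rho_\Lambda\dot a_\Lambda/a_\Lambda$ solves $\dot\Upsilon=\kappa_\Lambda-\Upsilon^2/\rho_\Lambda$ with $\Upsilon(-\infty)=1$. For $t\le T^-$ we have $0\le\kappa_\Lambda\le1$ and $\Lambda\mathsf c\le1/\beta\le C$, uniformly in $\Lambda$. So $\Upsilon(T^-)\le C$, and
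$$\Upsilon(T)\le C+\int_{T^-}^T\kappa_\Lambda\,dt\longrightarrow-\infty\qquad(\Lambda\to\infty).$$
This is the desired contradiction. ∎

For each small $\tau>0$, the intermediate value theorem gives $\Lambda$ in this interval such that
$$\frac{\dot a_\Lambda}{a_\Lambda}=-\frac{\dot\kappa_\Lambda}{2\rho_\Lambda}\,\tau^2\qquad\text{at }T_0:=T(\Lambda).\tag{5.1}$$
We use this $\Lambda$ and normalize $a_\Lambda(T_0)=1$. By compactness, all bounds on the model are uniform in $\tau$.

**Lemma 5.2.** Let $\Omega^\circ$ and $Y^\circ=\dot w^\circ/w^\circ$ be the potential and the logarithmic derivative in (2.4) for one of the three model layers. There is $\epsilon_0>0$ with the following property. Suppose $|\Omega-\Omega^\circ|\le\epsilon\le\epsilon_0$ on $[T_-,t_1]$, where $t_1\le T_0$. Then the solution of $\dot Y=\Omega-Y^2$ with $Y(T_-)=Y^\circ(T_-)$ exists there and satisfies $|Y-Y^\circ|\le C\epsilon\le\frac1{10}$. The constants do not depend on $T_-$ or $t_1$.

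*Proof.* The function $Y^\circ$ is bounded, and $Y^\circ\ge\frac7{10}$ for $t\le-C$. Also
$$\partial_t(Y-Y^\circ)=-(Y+Y^\circ)(Y-Y^\circ)+(\Omega-\Omega^\circ).$$
As long as $|Y-Y^\circ|\le\frac1{10}$, the damping coefficient is bounded, and it exceeds 1 outside an interval of bounded length. A continuity argument finishes the proof. ∎

In particular, the corresponding $w$ is growing, with a uniform constant.

## 6. Proof of Theorem 2

We construct configurations $U_j$ for $j\ge-2$, starting from $U_{-2}=U_*$. Layer $j$ turns $U_j$ into $U_{j+1}$ by Proposition 3.1, with parameters $P_j,Q_j,N_j$ and $\lambda_j=P_j^{Q_j}$. The parameter $\tau$ is chosen last, sufficiently small.

### 6.1 Scales

Fix an integer $Q\ge\max\{Q_*,\,25/\theta,\,2C_1(m+3)\}$. Put
$$\tau_0=\tau,\qquad\tau_{j+1}=\tau_j^{50/\theta},\qquad p_j=\tau_j^{-\theta}.$$
Let $Q_j=Q$ for $j\le2$, and set
$$P_{-2}=\exp(\tau^{-21}),\qquad P_{j+1}=\lambda_j^2,\quad N_j=4(Q_j+1)\qquad(j\ne1).$$
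The initial time will be $T_-=-R$. We set
$$R=4(m+3)\log\lambda_1,\qquad P_2=\lambda_1^2\,\mathrm e^{2C_2R},$$
with $C_2$ from Lemma 6.1 below. Thus $R$ is a fixed multiple of $\tau^{-21}$, and $P_2$ is a fixed power of $\lambda_1$. Fix $N_1\ge Q$, independent of $\tau$, with $\lambda_1^{-N_1}\le\lambda_2^{-2}$.

For $j\ge2$, put $Q_{j+1}=Q_j+1$ if $P_{j+1}\ge P_*(Q_j+1,4(Q_j+2))$, and $Q_{j+1}=Q_j$ otherwise. For small $\tau$ we then have
$$P_j\ge P_*(Q_j,N_j),\qquad\lambda_j^{-N_j}\le\lambda_{j+1}^{-2},\qquad Q_j\to\infty,\qquad P_j\ge\tau_j^{-200}\ \ (j\ge0).$$
So the size and residual produced at one step are admissible at the next. Moreover,
$$Q_j\log\lambda_j\le\sqrt{p_{j-1}}\qquad(j\ge2).\tag{6.1}$$
Indeed, the left side is at most $C_{m,Q}\,\tau^{-21}(2Q+2j)^j$, and the right side equals $\tau^{-25(50/\theta)^{j-2}}$.

### 6.2 Solvability

Consider the condition
$$[D-D_*](t,y)\le\tau^{-5}\mathrm e^{t/2}+\tau^{100}\qquad\text{for all }y.\tag{6.2}$$

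**Lemma 6.1.** There is $C_2$, depending only on the equilibrium, such that the following holds for small $\tau$. Let $U$ be a configuration on $[-R,T]$, where $T_0-2\tau\le T\le T_0$.

* **(a)** If (6.2) holds on $[-R,T]$, then $U$ is $P_{-2}$-solvable.
* **(b)** Fix $K,\delta>0$ with $25K\delta^2\le1$, and put $t_0=T_0-\delta$. Suppose (6.2) holds on $[-R,t_0]$. Suppose that on $[t_0,T]$, $U$ is $K$-convex and $[D]\le p$, where $p\ge2$. Then $U$ is $p^C\mathrm e^{C_2R}$-solvable.

*Proof.* By (3.1), $\mathcal J\eta=f$ is a linear ODE in $L^2_\sigma$. A solution on a subinterval can be continued across an adjacent interval $I'$. This costs a factor $\exp(C\int_{I'}d^4\,dt)$, times fixed powers of $\sup d$ and $R$.

(a) At the equilibrium, $\mathcal J=\partial_t^2+\mathcal K$ with $\mathcal K$ bounded. The operator $\mathcal K$ is self-adjoint, because $\nabla F_*$ and $\nabla\Phi_*$ are parallel. On $[-R,-1/\tau]$, solve with zero Cauchy data on the spectral subspace $\mathcal K\ge0$, and with zero Dirichlet data on the subspace $\mathcal K<0$. This gives a right inverse of norm at most $CR^2\le\tau^{-43}$.

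On this interval, the Jacobi operator of $U$ differs from that of $U_*$ by at most $C\tau^{100}$ in norm. For the term $\mathcal A^{-1}$, this follows by comparing quadratic forms. A Neumann series therefore gives a right inverse for $U$ there. Continuing forward to $T$ costs $\exp(C\tau^{-20})$, and the total is less than $P_{-2}$.

(b) Let $\eta\in H^1_0([t_0,T];L^2_\sigma)$. Since $\mathcal A^{-1}\ge0$, Poincaré's inequality gives
$$-(\mathcal J\eta,\eta)\ge\iint\big(|\partial_t(M\eta)|^2-\mathcal H(\eta)\big)\ge\frac12\iint|\partial_t(M\eta)|^2\ge c\,p^{-C}\|\eta\|_{H^1L^2}^2 .$$
The Lax–Milgram theorem and (3.1) give a solution on $[t_0,T]$ of norm at most $Cp^C\|f\|$. Continue it backward to $-R$. By (6.2), $\int_{-R}^{t_0}d^4\,dt\le CR$. ∎

### 6.3 The first layers

We work on $[-R,T_0]$. For $j=-2,-1,0$, let $e_j$ be the direction of the corresponding model layer. Take the solution of (2.4) for $U_j$ that has the model's logarithmic derivative at $-R$. Scale it so that the resulting amplitude $a_j$ has the model's value at $T_0$. Add layers $-2$ and $-1$ with amplitudes $a_{-2}$ and $a_{-1}$.

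We apply Lemma 5.2, Lemma 6.1(a) and Proposition 3.1 in turn. The three solutions are growing. The jets at $y_0$ and the amplitudes agree with those of the model in $C^2_t$, up to an error $CR^2/P_{-2}\le\tau^{200}$. For $j\le0$ and all $y$,
$$[a_j]\le C\mathrm e^{t/2},\qquad[D_j-D_*]\le C\mathrm e^{t/2}+2/P_{-2}.\tag{6.3}$$
In particular, the hypotheses of those three statements hold at each of these steps.

We now fix the remaining constants, independently of $\tau$. From here on, $\Omega^\circ$ and $Y^\circ$ refer to the third model layer. By (6.3) we can choose $K$ such that $U_0$ is $(K-1)$-convex and $\sqrt K\ge1+\sup|Y^\circ|$. Then we choose a small $\delta$ with $25K\delta^2\le1$, and put $t_0=T_0-\delta$, so that the following two statements hold.

First, **$(U_0,e_0,a_0)$ is primed at scale $\tau$.** In the model, $\partial_eF_*\ne0$ and $\nabla\phi\neq0$, while $\partial_e\phi(T_0)=0$. So $|G|\ge c$, and $\Gamma\ge c$ by Lemma 5.1. This gives (W1), and (5.1) gives (W2). By (2.6), $\Theta(a_0)=G+O(\tau^2)$ at $T_0$. Its time derivative is bounded, so (W3) holds for small $\delta$.

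Second,
$$a_0\le1-c\qquad\text{on }[-R,t_0].\tag{6.4}$$
Indeed, Taylor expansion at $T_0$ gives $\dot a_\Lambda(t_0)>0$ and $a_\Lambda(t_0)\le1-c\delta^3$ when $\tau\ll\delta\ll1$. The function $\rho_\Lambda\dot a_\Lambda$ first increases from $0$ and then decreases. So $\dot a_\Lambda>0$ for all $t\le t_0$, and (6.4) follows.

### 6.4 The induction

Let $j\ge0$. Suppose that for each $0\le i\le j$:

* $(U_i,e_i,a_i)$ is primed on $[-R,T_i]$ at scale $\tau_i$, and $|M_ie_i|a_i$ is growing;
* $U_i$ is $(K-1+\sum_{0\le l<i}\tau_l^{1/2})$-convex on $[t_0,T_i]$;
* if $i\ge1$, this triple came from the previous one by Proposition 4.2.

This holds for $j=0$. Let $A_i$ and $\hat t_i$ be the associated constants and times. Note that $\sum_l\tau_l^{1/2}<1$, $T_i\ge T_0-2\tau$ and $\hat t_i>t_0$.

By (3.2) and (6.3), layer $0$ gives $[D_1-D_*]\le C\tau^{-4}\mathrm e^{t/2}+3/P_{-2}$. By (3.2) and (4.3), each later layer, once added, satisfies
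$$[D_{i+1}-D_i]\le\tau_i^{100}\qquad\text{for }t\le\hat t_{i-1},\quad i\ge1.\tag{6.5}$$
So $U_j$ satisfies (6.2) on its whole interval if $j\le1$, and on $[-R,t_0]$ if $j\ge2$. By Lemma 6.1 and the choice of $P_2$, it is $P_j$-solvable. Hypothesis (b) of Proposition 3.1 holds for the amplitude $A_ja_j$, by (W1), the growing property and (4.2). We add layer $j$ and obtain $U_{j+1}$. Part 1 of Proposition 4.2 gives the required convexity.

It remains to check the hypothesis of part 3. We claim that every candidate direction $e_q$ satisfies
$$|\Omega_q-\Omega^\circ|\le\epsilon_0\qquad\text{on }[-R,t_0].\tag{6.6}$$

Suppose first that $j=0$. Put $B_\infty=\sigma A_0+\frac23\mathsf k+q$ and $B(t)=B_\infty-\sigma A_0a_0(t)$. By (6.4), on $[-R,t_0]$ we have $B\asymp B_\infty\asymp\tau^{-3}$ and $[B]\le C\tau^{-3}$. Also $\sigma=O(\tau)$. The first identity in (4.5) holds at all times, so
$$v_q=B\,\big(v+O(\tau^4)\big),\qquad\kappa_q=BB_\infty\big(\kappa+O(\tau^4)\big).$$
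Here $v,\rho,\kappa$ refer to $(U_0,e_0)$, and the first error is in $C_t^2$. Therefore
$$\Omega_q=\frac{\partial_t^2|v|}{|v|}+\frac{\partial_t(\rho\dot B)+\kappa B_\infty}{\rho B}+O(\tau^4).$$
By (2.3), $\partial_t(\rho\dot B)=\kappa(B-B_\infty)$. So the middle term equals $\kappa/\rho$, and $\Omega_q=\Omega^\circ+O(\tau^4)$.

Now let $j\ge1$. The normalized candidate directions lie within $2\tau_1^3$ of $e_1$. By (6.5), $[D_{j+1}-D_1]\le2\tau_1^{100}$ on $[-R,t_0]$, while $[D_1]\le p_1$. So $\Omega_q$ differs from the potential of $(U_1,e_1)$ by at most $p_1^C\tau_1^3$. This proves (6.6).

Let $w_q$ have Cauchy data $(1,Y^\circ(-R))$ at $-R$, and put $Y=\dot w_q/w_q$. By Lemma 5.2, $|Y-Y^\circ|\le\frac1{10}$ on $[-R,t_0]$. In particular $Y(t_0)\ge-\sqrt K$. On $[t_0,T_j]$, convexity and (2.4) give $\dot Y\ge-K-Y^2$. Since $5K\delta\le\sqrt K$, it follows that $Y\ge-2\sqrt K$ there.

Hence $w_q$ is positive and growing, with a constant $C_*$ that depends only on the model and on $K$. Part 3 of Proposition 4.2 now supplies $T_{j+1},e_{j+1},a_{j+1}$, and the induction continues.

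### 6.5 The limit

The times $T_j$ decrease to a limit $T_\infty$. Since $\hat t_{j+1}\ge T_{j+1}-\tau_{j+1}>\hat t_j$, the times $\hat t_j$ increase to $T_\infty$.

Let $w_j$ be the weight in (3.3) for layer $j$. By (4.3) and (6.1),
$$w_j(t)\le\mathrm e^{-\sqrt{p_{j-1}}}\le\lambda_j^{-Q_j}\qquad\text{for }t\le\hat t_{j-1},\quad j\ge2.\tag{6.7}$$
So, wherever $t\le\hat t_{j-1}$ or $|y-y_0|>1/P_j$, the derivatives of $U_{j+1}-U_j$ of order $k\le Q_j$ are at most $2P_j^{C_1(1+k)-Q_j}$. Since $Q_j\to\infty$, the sequence $U_j$ converges in $C^\infty$ on compact subsets of
$$\big([-R,T_\infty]\times\mathbb T^2\big)\setminus\{(T_\infty,y_0)\}.$$
By (3.3), $U_j$ and all its pure time derivatives also converge uniformly on $[-R,T_\infty]\times\mathbb T^2$.

The limit $U$ has $E(U)=0$. Lemma 2.1 gives a smooth solution of (1.1) on $[-R,T_\infty)$. The translation used in that lemma is smooth up to $T_\infty$.

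**Initial data.** For $j\le1$, the growing property gives
$$w_j(-R)\le CP_j\,\mathrm e^{-R/2}\le\lambda_j^{-m-2}.$$
For $j\ge2$ the same bound follows from (6.7). By (3.3) and the choice of $Q$, all derivatives of $U-U_*$ of order at most $m+2$ are bounded at $t=-R$ by $2\sum_j\lambda_j^{-1/2}$. This tends to $0$ with $\tau$, which proves conclusion 1.

**Blow-up.** By (6.5), $[D-D_{j+1}]\le2\tau_{j+1}^{100}$ at time $\hat t_j$. By part 2 of Proposition 4.2 and (2.2),
$$\|\omega(\hat t_j)\|_{L^\infty}\ge\tfrac12\tau_j^{-1},\qquad\|\nabla F(\hat t_j)\|_{L^\infty}\ge\tfrac12\tau_j^{-1}.$$
This proves conclusion 2.

**Regularity at the singular time.** Let $X^j$ be the first component of $U_j$. It has degree one and positive Jacobian, so it is a diffeomorphism at each time. Put $u^j=\dot X^j\circ(X^j)^{-1}$ and $F^j=F_*\circ(X^j)^{-1}$.

Both $[D_j]$ and $[D_{j+1}]$ are at most $P_j$. So the increments from $j$ to $j+1$ of $(X^j)^{-1}$, $u^j$ and $F^j$ have Lipschitz constants at most $CP_j^2$. By (3.3), their sup norms are at most $P_j^{C-Q_j}$. Since $Q_j\to\infty$, interpolation shows that all three sequences converge in $C^\alpha$ for every $\alpha<1$, uniformly on $[-R,T_\infty]$.

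In particular, $X(t)$ is a homeomorphism up to and including $t=T_\infty$. Away from $(T_\infty,y_0)$ it is smooth with Jacobian one. So $u$ and $F$ are smooth away from $(T_\infty,x_*)$, where $x_*=X(T_\infty,y_0)$. This proves conclusion 3.

Shifting time by $R$ gives Theorem 2, with $T_*=R+T_\infty$. ∎

## References

[AB] L. Alpöge, T. Buckmaster, *Blowup for the Boussinesq equations with smooth forcing*, manuscript, 2026.

[Ax] *Finite-time blow-up for axisymmetric Euler equations with swirl*, arXiv:2612.10322.

[BCGH] L. Boubendir, P. Constantin, H. Grayer II, Z. Hu, *Reconnection in 2D inertial magnetohydrodynamics*, arXiv:2610.23494.

[Br] Y. Brenier, *The least action principle and the related concept of generalized flows for incompressible perfect fluids*, J. Amer. Math. Soc. 2 (1989).

[CH] J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data*, Part I: arXiv:2210.07191; Part II: Multiscale Model. Simul.

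[Ch] H. Choi, *Linear and nonlinear instability in two-dimensional inertial magnetohydrodynamics*, arXiv:2609.14366.

[CoH] P. Constantin, Z. Hu, *Electric inertia and ideal magnetic reconnection in 2D*, arXiv:2604.15568.

[CLM] D. Córdoba, A. Laín-Sanclemente, L. Martínez-Zoroa, *Finite-time singularity via multi-layer degenerate pendula for the 2D Boussinesq equation with uniform $C^{1,\sqrt{4/3}-1-\varepsilon}\cap L^2$ force*, Adv. Math. 480 (2025), 110480.

[CM] D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.

[FV] S. Friedlander, M. M. Vishik, *Instability criteria for the flow of an inviscid incompressible fluid*, Phys. Rev. Lett. 66 (1991).

[LH] A. Lifschitz, E. Hameiri, *Local stability conditions in fluid dynamics*, Phys. Fluids A 3 (1991).

[OA] OpenAI, *Finite time blowup for the Euler equation*, preprint, 2026. Exposition by F. Zheng, arXiv:2610.02509.

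[OP] M. Ottaviani, F. Porcelli, *Nonlinear collisionless magnetic reconnection*, Phys. Rev. Lett. 71 (1993).

[Se] R. T. Seeley, *Extension of $C^\infty$ functions defined in a half space*, Proc. Amer. Math. Soc. 15 (1964).

[Z] F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
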